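\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tH}{\widetilde{\mathbf{H}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Ind}{Ind}

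\begin{document}
\title{Brou\'e's conjecture for blocks whose inertial quotient is cyclic or acts freely}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p\geq 5$, and let $B$ be a $p$-block of a finite group with abelian defect group $D$ and inertial quotient $\EE$. We prove Brou\'e's abelian defect group conjecture for $B$, over a complete discrete valuation ring, whenever the elements of $\EE$ that act on $D$ as reflections generate a cyclic group. This includes every block for which $\EE$ is cyclic, and every block for which $\EE$ acts freely on $D\setminus\{1\}$. Along the way we reduce the conjecture, for arbitrary blocks and $p\geq5$, to a statement about isolated blocks of quasisimple groups.

\medskip
Keywords: Block theory; Brou\'e's conjecture; inertial quotient; derived equivalence; reflections; finite groups of Lie type.
\end{abstract}

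\section{Introduction}

Over a suitable $p$-adic ring $\cO$, the group algebra of a finite group $G$ is a product of blocks, and each block $B$ determines a $p$-subgroup $D$ up to conjugacy, its defect group. Brou\'e's conjecture \cite{Broue} predicts that if $D$ is abelian, then $B$ is derived equivalent to its Brauer correspondent in $N_G(D)$.

The conjecture is known for many families of groups. For arbitrary $G$, it holds when $D$ is cyclic \cite{Rickard89,Rouquier} and when $B$ is nilpotent \cite{Puig88}. Marcus \cite{Marcus} reduced the case of principal blocks to an equivariant statement about simple groups. We know of no published reduction for arbitrary blocks. The difficulty there is that $D$ may induce outer automorphisms on the components of $G$, and equivalences need not extend across a quotient of order $p$.

Choose a maximal $B$-Brauer pair $(D,e_D)$. The \emph{inertial quotient} $\EE=N_G(D,e_D)/C_G(D)$ is a $p'$-group acting faithfully on $D$. In both of the cases above $\EE$ is cyclic and acts freely on $D\setminus\{1\}$, and each of these two conditions has been studied on its own. For $|\EE|\leq 4$, Usami and Puig \cite{Usami,PU} constructed perfect isometries. For free actions, Puig \cite{Puig91} constructed a stable equivalence; see also \cite{KL} and the recent extension \cite{HZZ}. These results stop short of a derived equivalence.

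More is known when $p=2$. McKernon \cite{McK} classified the blocks with homocyclic defect group for which $\EE$ contains a Singer cycle. Ardito and McKernon \cite{AM} treated cyclic groups acting freely, and Zhou and Zhang \cite{ZZ} proved Brou\'e's conjecture when $|\EE|$ is prime. Our starting point is the idea of \cite{McK}: after reducing $B$, one compares $\EE$ with the inertial quotient of a component of $G$, and excludes the component if it contributes automorphisms that centralise too much of $D$. At odd primes the automorphisms to look for are the \emph{reflections}, by which we mean the elements $x\neq1$ such that $[D,x]$ is cyclic.

From now on $\cO$ is a complete discrete valuation ring of characteristic $0$, its residue field $k$ is algebraically closed of characteristic $p\geq5$, and its field of fractions is large enough for all the groups that appear.

\begin{theorem}\label{main}
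Let $p\geq5$, let $G$ be a finite group, and let $B$ be a block of $\cO G$ with abelian defect group $D$ and inertial quotient $\EE$. If the reflections in $\EE$ generate a cyclic group, then $B$ is derived equivalent to its Brauer correspondent in $\cO N_G(D)$. In particular, this holds in each of the following cases:
\begin{enumerate}
\item $\EE$ is cyclic;
\item $\EE$ acts freely on $D\setminus\{1\}$, or just on $[D,\EE]\setminus\{1\}$;
\item every element of $\EE$ has determinant $1$ on $\Omega_1(D)$;
\item $D\cong(C_{p^m})^n$ with $n\geq3$, and $\EE$ contains an element of order $p^n-1$.
\end{enumerate}
\end{theorem}

The proof passes through a reduction that makes no assumption on $\EE$. To state it we need three terms.
\begin{itemize}
\item A quasisimple group $L$ is \emph{generic} if it is a quotient of a quasisimple group $\bG^F$, where $\bG$ is a simple simply connected algebraic group in characteristic different from $p$, and $F$ is a Steinberg endomorphism.
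\item A block $b$ of a quasisimple group $L$ is \emph{isolated} if, whenever $L$ is such a quotient, the block of $\bG^F$ dominating $b$ lies in a series $\cE_p(\bG^F,s)$ with $C^\circ_{\bG^*}(s)$ in no proper Levi subgroup. This is no condition if $L$ is not generic.
\item A block $b$ of $L$ with defect group $T\neq1$ is \emph{good} if the following holds for each group $\Gamma$ that stabilises $b$, with $\Inn(L)\leq\Gamma\leq\Aut(L)$ and $p\nmid[\Gamma:\Inn(L)]$. For some characteristic subgroup $Q\neq1$ of $T$, there is a splendid Rickard complex between $b$ and its Brauer correspondent in $N_L(Q)$ whose homotopy class is $N_\Gamma(Q)$-stable.
\end{itemize}
For $Q=T$, goodness is a weak version of the usual equivariant form of the conjecture: the complex must be stable, but need not extend.

\begin{theorem}\label{reduction}
Let $p\geq5$. Suppose that every isolated block with non-trivial abelian defect groups, of every quasisimple group with centre of order prime to $p$, is good. Then Brou\'e's conjecture holds for all $p$-blocks with abelian defect groups of all finite groups.
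\end{theorem}

Both theorems use the classification of finite simple groups. We make no claim for $p\leq3$.

We treat reflections in Section \ref{sec:refl}, and in Section \ref{sec:tools} we assemble the equivalences that let us change the group. In Section \ref{sec:structure} we use them to make the block of every component isolated, and then show that a component with non-cyclic defect group contributes a non-cyclic reflection group to $\EE$, unless it is a quotient of $SL_2(p^n)$. The two theorems are deduced in Section \ref{sec:proof}.

\section{Reflections}\label{sec:refl}

Let $x$ be a $p'$-automorphism of an abelian $p$-group $D$, so that $D=[D,x]\times C_D(x)$. Then $x$ is a reflection exactly when its fixed points form a hyperplane of the vector space $\Omega_1(D)$. Write $R(\EE)$ for the subgroup generated by the reflections in $\EE$.

\begin{lemma}\label{cases}
In each of the four cases listed in Theorem \ref{main}, $R(\EE)$ is cyclic.
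\end{lemma}
\begin{proof}
Case (1) is clear. In case (2), suppose that $x\in\EE$ is a reflection. It has no non-trivial fixed points on $[D,\EE]$, so $[D,\EE]=[D,x]$ is cyclic. Since $\EE$ acts faithfully on this group, $\EE$ is cyclic. In case (3) there are no reflections, because a reflection has exactly one eigenvalue different from $1$.

In case (4), Kantor's theorem \cite{Kantor} places $\EE$ inside $\Gamma L_1(p^n)$ in its action on $\Omega_1(D)$; see \cite[\S2]{McK}. A non-identity map $v\mapsto av^\sigma$ fixes at most $p^{n/2}$ vectors, since the ratio of two non-zero fixed vectors is fixed by $\sigma$. As $n/2<n-1$, there are no reflections.
\end{proof}

\section{Tools for Changing the Group}\label{sec:tools}

We use the same symbol for a block and its idempotent, and we regard bimodules as modules for a direct product. A Morita equivalence is \emph{basic} if its bimodule has endopermutation source. By \cite[Corollary 7.4]{Puig99}, this is the case when the vertices of the bimodule meet both direct factors trivially. A Rickard complex is \emph{splendid} if its terms are $p$-permutation modules with vertices of this kind. For standard block theory we refer to \cite{Linckelmann}.

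\begin{proposition}[\cite{Puig99,PZ,BP}]\label{local}
Suppose that two blocks are basic Morita equivalent or splendidly Rickard equivalent. Then there is an isomorphism between their defect groups that identifies their fusion systems, and their Brauer correspondents are Morita equivalent.
\end{proposition}

Thus equivalences of either kind preserve both the hypothesis and the conclusion of Theorem \ref{main}. We will argue by induction on $\nu(G)$, the product of the orders of the non-abelian composition factors of $G$. This is multiplicative in extensions and does not increase on passing to subgroups.

As in \cite{McK}, a block $B$ of $G$ is \emph{reduced} if every block of a normal subgroup covered by $B$ is $G$-stable, and $N\leq Z(G)O_p(G)$ whenever $B$ covers a nilpotent block of $N\lhd G$. The next result collects the reductions of Fong--Reynolds and K\"ulshammer--Puig \cite{KP}; see \cite[\S3]{McK}.

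\begin{proposition}\label{fong}
Let $B$ be a block of $G$ covering a block $b$ of $N\lhd G$. Then $B$ is basic Morita equivalent to each of the following:
\begin{enumerate}
\item a block of the stabiliser of $b$ in $G$ that covers $b$;
\item if $b$ is nilpotent, a block of a group $G'$ with $\nu(G')\leq\nu(G/N)$;
\item a reduced block of a group $G'$ with $\nu(G')\leq\nu(G)$.
\end{enumerate}
\end{proposition}

To extend equivalences from a normal subgroup we use Marcus's method. Allowing a central extension means that we only have to check stability.

\begin{proposition}\label{extend}
Let $K\lhd G$ and $H\leq G$ with $G=KH$, and put $M=K\cap H$. Let $b$ be a $G$-stable block of $K$ and $c$ an $H$-stable block of $M$. Put
\[\Delta=\{(g,h)\in G\times H\mid gh^{-1}\in K\}\cong K\rtimes H,\]
and let $K\times M\leq\Delta_1\lhd\Delta$ with $p\nmid[\Delta:\Delta_1]$. Suppose that one of the following is given:
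\begin{enumerate}
\item a $\Delta$-stable $\cO\Delta_1$-module $X$ that induces a Morita equivalence between $b$ and $c$, and whose vertices meet $K\times1$ and $1\times M$ trivially;
\item in the case $\Delta_1=K\times M$, a splendid Rickard complex $X$ between $b$ and $c$ whose homotopy class is $\Delta$-stable.
\end{enumerate}
Then every block of $G$ covering $b$ is equivalent to a block of a central extension of $H$ by a $p'$-group. The equivalence is basic Morita in case (1) and splendid Rickard in case (2).
\end{proposition}
\begin{proof}
In case (2), delete the contractible summands of $X$. In both cases $X$ is then indecomposable and stable up to isomorphism. Its endomorphism ring is local with residue field $k$, and $\Delta/\Delta_1$ is a $p'$-group, so the only obstruction to extending $X$ to $\Delta$ is a class in $H^2(\Delta/\Delta_1,k^\times)$ \cite{Dade84}.

Realise this class by a central extension with kernel a cyclic $p'$-group $Z$. Since $\Delta/\Delta_1$ is a quotient of $G/K\cong H/M$, we may pull the extension back to groups $\widehat H\leq\widehat G$, with normal subgroups $M\times Z$ and $K\times Z$. Now $X$ extends to the corresponding group $\widehat\Delta$, with $Z\times1$ acting trivially and $1\times Z$ acting by a linear character.

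By Marcus's theorem \cite[\S\S3--4]{Marcus}, inducing this extension to $\widehat G\times\widehat H$ gives a Morita equivalence in case (1), and a Rickard equivalence in case (2), between $\cO Gb$ and a sum of blocks of $\cO\widehat H$. Extension across a $p'$-quotient and induction preserve the condition on vertices, and they preserve $p$-permutation modules.
\end{proof}

The next lemma lets us enlarge a normal subgroup without changing the block. It is a version for groups of the duality between gradings and actions \cite{CM}.

\begin{lemma}\label{enlarge}
Let $G^+=KG$, where $K$ and $N=K\cap G$ are normal in $G^+$ and $K/N$ is an abelian $p'$-group. Let $\mu\leq\cO^\times$ be the group of roots of unity of order dividing $[K:N]$. There is a group $\widehat G=A\rtimes G^+$, with $A$ an abelian $p'$-group containing $\mu$, such that:
\begin{enumerate}
\item $\mu$ is central and $K\times\mu$ is normal in $\widehat G$, and each element of $A$ acts on $K\times\mu$ by $(g,u)\mapsto(g,\lambda(g)u)$ for a linear character $\lambda$ of $K/N$;
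\item each block $B$ of $G$ is basic Morita equivalent to a block $\widehat B$ of $\widehat G$. This block shares a defect group with $B$, covers the blocks of $N$ that $B$ covers, and lies over the inclusion character of $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G^+$ acts on $G^+/G\cong K/N$, with $K$ acting by translations and $G$ by automorphisms. Let $A$ be the group of functions $K/N\to\mu$ that are constant multiples of linear characters, and identify $\mu$ with the constant functions. Then $G^+$ acts on $A$. A translation multiplies each such function by a constant, which gives (1).

Evaluation at the identity is a linear character $\chi$ of $A$. The functions in $A$ separate points, so the stabiliser of $\chi$ in $\widehat G$ is $A\rtimes G$. The part of $\cO(A\rtimes G)$ lying over $\chi$ is isomorphic to $\cO G$ as an interior $G$-algebra. Now (2) follows from the Fong--Reynolds correspondence.
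\end{proof}

Finally we need the Bonnaf\'e--Rouquier equivalence. Let $\bH$ be a connected reductive group with connected centre, in characteristic different from $p$, and let $F$ be a Steinberg endomorphism. For a semisimple $p'$-element $s\in\bH^{*F}$, write $e_s^{\bH}$ for the sum of the blocks in $\cE_p(\bH^F,s)$. Let $\bM$ be an $F$-stable Levi subgroup dual to the smallest Levi subgroup containing $C_{\bH^*}(s)$. The pair $(\bM,e_s^{\bM})$ is determined by $e_s^{\bH}$ up to $\bH^F$-conjugacy, and its stabiliser in $\bH^F$ is $\bM^F$. Choose a parabolic subgroup $\bP$ with Levi complement $\bM$, let $\bY$ be its Deligne--Lusztig variety, and put
\[V=H_c^{\dim\bY}(\bY,\cO)e_s^{\bM}.\]

\begin{proposition}\label{BR}
The bimodule $V$ does not depend on $\bP$. It induces a Morita equivalence between $\cO\bH^Fe_s^{\bH}$ and $\cO\bM^Fe_s^{\bM}$, and it is projective relative to the diagonal copy of $\bM^F$ in $\bH^F\times\bM^F$.
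\end{proposition}
\begin{proof}
The equivalence is the main result of \cite{BR}, and the independence is \cite[Theorem 1.3]{BDR}. For the last claim we show that $V$ has an endosplit $p$-permutation resolution in the sense of \cite{Rickard96}; compare \cite{Miller}.

Let $C=G\Gamma_c(\bY,\cO)e_s^{\bM}$, a bounded complex of $p$-permutation modules whose only cohomology is $V$. Let $R$ be a $p$-subgroup of $\bH^F\times\bM^F$. By \cite[\S3.A]{BDR}, the Brauer quotient $C(R)$ is acyclic unless $R$ is conjugate to the diagonal copy of some $Q\leq\bM^F$. In that case $C(R)$ is the complex of a Deligne--Lusztig variety of $C_{\bH}(Q)$, cut by $\operatorname{br}_Q(e_s^{\bM})$. By \cite[Proposition 4.11, Theorem 4.14]{BDR}, the series occurring in this idempotent again have their connected dual centralisers inside the dual Levi subgroup. Hence, by \cite{BR}, the cohomology of $C(R)$ lies in one degree, the dimension of that variety.

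It follows that every Brauer quotient of $C\otimes_{\cO}C^*$ has cohomology only in degree $0$. A map of $p$-permutation modules that is surjective on all Brauer quotients is split, and dually for injective maps \cite{Bouc}. Splitting off terms from both ends, we find that $C\otimes_{\cO}C^*$ is homotopy equivalent to $\operatorname{End}_{\cO}(V)$. If $R$ is a vertex of a summand of $V$, then $\operatorname{End}_{\cO}(V)(R)\neq0$. So $C(R)$ is not acyclic, and $R$ is conjugate to a diagonal subgroup.
\end{proof}

\section{Component Structure}\label{sec:structure}

Let $B$ be a reduced block of $G$ with abelian defect group $D$. Then $F^*(G)$ is the central product of $O_p(G)Z(G)$ and the components of $G$. Each component $L$ has a unique block $b_L$ lying under $B$. This block has defect group $D\cap L$ and is not nilpotent \cite[\S4]{McK}, so $D\cap L\not\leq Z(L)$. Let $G_0$ be the normal subgroup of elements that normalise every component and centralise $O_p(G)$.

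\begin{lemma}\label{index}
We have $C_G(D)\leq G_0$ and $p\nmid[G:DF^*(G)]$. The inertial quotient of the block of $G_0$ covered by $B$ is a subgroup of $\EE$.
\end{lemma}
\begin{proof}
An element of $C_G(D)$ centralises $O_p(G)\leq D$ and a non-central subgroup of each component, so it lies in $G_0$. This gives the first and last claims. It also shows that $B$ is the only block of $G$ covering its block of $G_0$. That block is stable and $D\leq G_0$, so $p\nmid[G:G_0]$ by \cite[Theorem 15.1]{Alperin}.

The group $G_0/F^*(G)$ embeds in the product of the groups $\Out(L)$, so it is solvable. Let $N_1/N_2$ be a chief factor of $G$ between $F^*(G)$ and $G_0$ that is a $p$-group. The block of $N_2$ covered by $B$ is stable, so $N_1=(D\cap N_1)N_2$. Hence $p\nmid[G_0:DF^*(G)]$.
\end{proof}

\subsection{Blocks of Quasisimple Groups}

Let $\bG^F$ be as in the definition of a generic group. We use the regular embedding $\bG\leq\tG=(\bG\times\mathbf{T}_0)/Z(\bG)$, where $\mathbf{T}_0$ is the standard maximal torus. Field and graph automorphisms act on $\tG$, so the automorphism group of the simple group $\bG^F/Z(\bG^F)$ acts on $\tG^F$ \cite[Theorem 2.5.1]{GLS}. The inner-diagonal automorphisms act as the inner automorphisms of $\tG^F$.

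When $F$ is a Frobenius endomorphism over $\mathbb{F}_q$, we write $e$ for the order of $q$ modulo $p$. We need the following part of the classification of the blocks of $\tG^F$. For good primes it comes from \cite{BMM,CE,En08}. For $E_8$ and $p=5$ it comes from \cite{En00,KM13,KM25} when $s$ is isolated, and from a proper Levi subgroup, via \cite{BDR}, when it is not. The statement on basic sets is from \cite{GH}.

\begin{theorem}\label{lie}
Suppose that $F$ is a Frobenius endomorphism and $p\nmid|Z(\bG)^F|$. Let $\tilde b$ be a block in $\cE_p(\tG^F,s)$ with abelian defect groups, and put $\bC=C_{\tG^*}(s)$. Then there is a unipotent $e$-cuspidal pair $(\bL_s,\lambda_s)$ of $\bC$ with the following properties.
\begin{enumerate}
\item The inertial quotient of $\tilde b$ is $W=W_{\bC^F}(\bL_s,\lambda_s)$, and the defect group is dual to $Z(\bL_s)^F_p$ as a $W$-module.
\item If $s$ is isolated, then there are an $e$-split Levi subgroup $\bL$ of $\tG$ and a maximal Brauer pair $(\widetilde T,f)$ with $\widetilde T=Z(\bL)_p^F$, $\bL=C^\circ_{\tG}(\widetilde T)$ and $\bL^F=C_{\tG^F}(\widetilde T)$.
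\item In the situation of (2), let $\bX\geq\bL$ be a proper $e$-split Levi subgroup, and let $c$ be the block of $\bX^F$ containing $(\widetilde T,f)$. The characters of $c$ in $\cE(\bX^F,s)$ form a basic set for $c$. Up to a common factor, their degree polynomials are those of the $e$-Harish-Chandra series of $C_{\bX^*}(s)$ above $(\bL_s,\lambda_s)$.
\end{enumerate}
\end{theorem}

The next lemma controls the outer automorphisms that a defect group can induce.

\begin{lemma}\label{field}
Let $L$ be a generic quotient of $\bG^F$, and let $b$ be a block of $L$ with abelian non-central defect group $T$. Suppose that no nilpotent block of $\tG^F$ lies above $b$. Then every automorphism of $L$ of $p$-power order that centralises $T$ is inner-diagonal.
\end{lemma}
\begin{proof}
Suppose not. Since $p\geq5$, some power $y$ of the automorphism is induced by an endomorphism $F'=\operatorname{ad}(g)F_0$, where $F_0^p=F$ and $g\in\bG_{\mathrm{ad}}^F$. Thus $F'^p=\operatorname{ad}(h)F$ for some $h\in\bG$. If $F$ is a Frobenius endomorphism, then $q=q_0^p$ and so $p^2$ divides $\Phi_e(q)$.

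First suppose that $p\nmid|Z(\bG)^F|$, and identify $T$ with its lift to $\bG^F$. We claim that $\bM=C_{\bG}(T)$ is a Levi subgroup. If $p$ is good, this follows by taking centralisers one element at a time, since Levi subgroups of $\bG$ have simply connected derived subgroups. Otherwise $\bG=E_8$ and $p=5$. As $b$ is not nilpotent, $W\neq1$ in Theorem \ref{lie}(1). Hence $Z(\bL_s)\cap[\bC,\bC]$ contains a non-trivial $\Phi_e$-torus, and $T$ has an element of order $25$. The only centraliser of a $5$-element of $E_8$ that is not a Levi subgroup has type $A_4A_4$, and its centre has order $5$. So our element has a proper Levi subgroup as its centraliser. The prime $5$ is good for this subgroup, and the claim follows as before.

Put $\bZ=Z(\bM)^\circ$. Since $T$ is a central defect group of a block of $\bM^F$, it is the Sylow $p$-subgroup of $Z(\bM)^F$. It lies in $\bZ$, because $Z(\bM)=Z(\bG)\bZ$ and $p\nmid|Z(\bG)^F|$. Both $F$ and $F'$ fix $T$ pointwise, so $F'$ normalises $\bM$ and $h\in\bM$. Therefore $F'^p=F$ on $\bZ$, and $T\leq\bZ^{F'}\leq\bZ^F$. Taking determinants on the cocharacter lattice of $\bZ$ gives
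\[[\bZ^F:\bZ^{F'}]=\pm\det(1+F'+\dots+F'^{p-1})\equiv\pm\det(F'-1)^{p-1}\equiv0\pmod p,\]
since $p$ divides $|\bZ^{F'}|=|\det(F'-1)|$. This is impossible, as $T$ is a Sylow subgroup of $\bZ^F$.

Now suppose that $\bG^F=SL_n^\varepsilon(q)$, with $p$ dividing both $n$ and $q-\varepsilon$. Write $(q-\varepsilon)_p=p^a$, so that $a\geq2$ and $(q_0-\varepsilon)_p=p^{a-1}$. By \cite{FS}, a block of $GL_n^\varepsilon(q)$ above $b$ has as defect group a Sylow subgroup of the centraliser $\prod_iGL_{m_i}((\varepsilon q)^{d_i})$ of its semisimple label. If every $m_i$ were $1$, then Proposition \ref{BR} would make the blocks of $\tG^F$ above $b$ nilpotent. So some $m_i\geq2$. The preimage of $T$ therefore contains an element $t$ whose set of eigenvalues $\Sigma$ is $\{\alpha,\alpha^{-1}\}$ or $\{\alpha,\alpha^{-1},1\}$, where $\alpha$ has order $p^a$.

We have $y(t)=zt$ for a scalar $z$ of $p$-power order, so $\Sigma^{\varepsilon q_0}=z\Sigma$. Multiplying together the elements on each side gives $z^2=1$ or $z^3=1$, so $z=1$. Then $\alpha^{\varepsilon q_0}\in\Sigma$, which is false because $\alpha^{\varepsilon q_0-1}$ has order exactly $p$.
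\end{proof}

Two families of blocks are known to satisfy Brou\'e's conjecture, and we check that they are good. Equivariance in the cyclic case was already considered in \cite{Marcus}.

\begin{proposition}\label{good}
Let $b$ be a block of a quasisimple group $L$ with defect group $T\neq1$, where $p\nmid|Z(L)|$. If $T$ is cyclic, or if $L/Z(L)\cong PSL_2(p^n)$, then $b$ is good.
\end{proposition}
\begin{proof}
Let $Q=\Omega_1(T)$, let $c$ be the Brauer correspondent of $b$ in $N_L(Q)$, and let $\Gamma$ be as in the definition of goodness. We first work over $k$. In both cases the bimodule $U=bkLc$ induces a stable equivalence of Morita type, and it is $N_\Gamma(Q)$-stable. We claim that there is a two-sided tilting complex $X$, isomorphic to $U$ modulo perfect complexes, whose restriction to the left is $N_\Gamma(Q)$-stable.

If $T$ is cyclic, take Rouquier's complex $P\to U_0$ \cite{Rouquier}. Here $U_0$ is the non-projective summand of $U$, and $P$ is a summand of its projective cover whose isomorphism type is determined by $U_0$ and the exceptional vertex of the Brauer tree. When there is no exceptional vertex, any vertex may take its place. We choose one fixed by $\Gamma$, which exists because $\Gamma$ preserves character degrees and hence the bipartition of the tree. The terms of the complex are then stable, and a one-sided tilting complex with two terms is determined by its terms.

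For $SL_2(p^n)$, take the equivalence of Okuyama \cite{Okuyama} and Yoshii \cite{Yoshii}; see also \cite{HLZ}. It lifts $U$, and it is a composite of steps leading from $A_0=kLb$ to $kN_L(Q)c$. The algebra $A_{i+1}$ is the endomorphism ring of a complex $P_i\to A_i$ of $(A_i,c)$-bimodules, where $P_i$ is the part of a projective cover indexed by a set $I_i$ of simple modules. Each $I_i$ is closed under the Frobenius twist, and diagonal automorphisms fix all the simple modules. So each step is compatible with every element of $N_\Gamma(Q)$, and the claim follows.

Let $\sigma\in N_\Gamma(Q)$. By the claim, ${}^\sigma X\cong X\otimes_cJ$ in the derived category, for some invertible bimodule $J$. Since ${}^\sigma U\cong U$, the bimodule $J$ is stably isomorphic to $c$. Both are indecomposable and non-projective, so $J\cong c$ and ${}^\sigma X\cong X$.

By truncating a projective resolution and then pushing out along injective hulls, we may represent $X$ by a bounded complex of projective bimodules, apart from a summand of $U$ in degree $0$. Projective bimodules are injective, so this is a splendid Rickard complex. For the same reason, morphisms between two complexes of this shape are the same in the homotopy and derived categories. Thus the homotopy class of $X$ is stable. Finally, $X$ lifts uniquely to a splendid Rickard complex over $\cO$ by \cite[Theorem 5.2]{Rickard96}, and uniqueness makes the lift stable.
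\end{proof}

\subsection{Passing to Isolated Blocks}

We now apply Proposition \ref{BR} inside an arbitrary finite group. Ruhstorfer \cite{Ruhstorfer} extended the Bonnaf\'e--Rouquier equivalence to certain groups of automorphisms. We will need only the stability of the bimodule, once Lemma \ref{enlarge} has taken us to a group with connected centre.

\begin{construction}\label{constr}
Let $B$ be a block of $G$, let $L$ be a generic component of $G$, and let $N$ be the product of its $t$ conjugates. Put $\bH=\bG^t$ and $\tH=\tG^t$, so that $N=\bH^F/Z_0$ for a central subgroup $Z_0$. The action of $G$ on $N/Z(N)$ gives an action on $\tH^F$. The map $\bH^F\to N$ is equivariant because $\bH^F$ is perfect.

Let $K_0/\bH^F$ be the Hall $p'$-subgroup of the abelian group $\tH^F/\bH^F$, and put
\[K=K_0/Z_0,\qquad G^+=(K\rtimes G)/\{(n^{-1},n)\mid n\in N\}.\]
Lemma \ref{enlarge} gives a group $\widehat G$ with normal subgroup $\widehat K=K\times\mu$, and a block $\widehat B$ that is basic Morita equivalent to $B$. Note that $\nu(\widehat G)=\nu(G)$.

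The action of $\widehat G$ on $\widehat K$ comes from an action on $\tH^F\times\mu$. We always let $\mu$ act on modules by its inclusion character. In this way $\widehat G$ acts on $\cO\tH^F$, each element acting as a bijective endomorphism of $\tH$ that commutes with $F$, followed by multiplication by a linear $p'$-character of $\tH^F/\bH^F$.

A block of $\widehat K$ covered by $\widehat B$ lifts to a block of $K_0$. This is covered by a unique block $\tilde b$ of $\tH^F$, lying in $\cE_p(\tH^F,s)$, say. The block $\tilde b$ contains a character in $\cE(\tH^F,s)$. Multiplying it by a non-trivial character of the $p$-group $\tH^F/K_0$ changes its series, so it restricts irreducibly to $K_0$. Hence $\tilde b$ and the block of $K_0$ have the same idempotent.
\end{construction}

\begin{theorem}\label{isolated}
Every block of a finite group $G'$ with abelian defect groups is basic Morita equivalent to a reduced block $B$ of a group $G$, with $\nu(G)\leq\nu(G')$, such that for every component $L$ of $G$:
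\begin{enumerate}
\item $b_L$ is isolated;
\item $p\nmid|Z(L)|$, and a defect group $D$ of $B$ induces inner automorphisms on $L$.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose $G$ and $B$ in the basic Morita equivalence class with $\nu(G)$ minimal. By Proposition \ref{fong}(3) we may take $B$ reduced. Let $L$ be a generic component, and apply Construction \ref{constr}.

\emph{Step 1: $D$ induces inner-diagonal automorphisms on $L$.} Suppose that a block of $\tG^F$ above $b_L$ is nilpotent. Then they all are, since they differ by linear characters. So $\tilde b$ is nilpotent, and $\widehat B$ covers a nilpotent block of $\widehat K$. As $\nu(\widehat G/\widehat K)<\nu(G)$, Proposition \ref{fong}(2) contradicts minimality. Thus Lemma \ref{field} applies, to $L$ and to each of its conjugates.

Let $\widehat G_1$ be the normal subgroup of elements of $\widehat G$ that act as inner automorphisms of $\tH^F\times\mu$. It contains $DF^*(G)$, and $[\widehat G:G]$ is prime to $p$. So Lemma \ref{index} gives $p\nmid[\widehat G:\widehat G_1]$.

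\emph{Step 2: a stable bimodule.} Suppose that $b_L$ is not isolated, and choose the presentation of $L$ accordingly. Then the Levi subgroup $\bM$ of $\tH$ attached to $s$ in Proposition \ref{BR} is proper. Let $\tilde c$ be the block of $\bM^F$ corresponding to $\tilde b$. As in Construction \ref{constr}, it is also a block of $M_0=\bM^F\cap K_0$.

By Proposition \ref{fong}(1) we may replace $\widehat G$ by the stabiliser of $\tilde b$. Let $H$ be the stabiliser of $(\bM,e_s^{\bM})$ in $\widehat G$, and put $H_1=H\cap\widehat G_1$. Since $\tH^F=K_0\bM^F$, a Frattini argument gives
\[\widehat G=\widehat KH,\qquad \widehat M:=\widehat K\cap H=(M_0/Z_0)\times\mu.\]
The action of $H_1$ on $\tH^F$ defines a homomorphism $H_1\to\bM^F/Z(\tH)^F$.

The variety $\bY$ is a disjoint union of translates of the corresponding variety for $\bH$. So its cohomology is induced from $\{(g,m)\in\tH^F\times\bM^F\mid gm^{-1}\in\bH^F\}$, and is unchanged when both sides are twisted by a linear character of $\tH^F/\bH^F$. A bijective endomorphism that commutes with $F$ and normalises $\bM$ only changes the parabolic subgroup $\bP$. By Proposition \ref{BR}, it follows that the block $\tilde c$ and the indecomposable bimodule $V\tilde c$ are $H$-stable.

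Put $\Lambda=\{(g,m)\in\tH^F\times\bM^F\mid gm^{-1}\in K_0\}\cong K_0\rtimes\bM^F$. This is normal in $\tH^F\times\bM^F$, and the quotient $P$ is an abelian $p$-group. The module $V\tilde c$ is induced from $\Lambda$. Therefore $P$ acts transitively on the isomorphism classes of indecomposable summands of its restriction to $\Lambda$, and each of these summands induces to $V\tilde c$. The $p'$-group $H/H_1$ acts compatibly on $P$ and on this set of classes. By Glauberman's fixed point lemma, one summand $U$ is $H$-stable.

\emph{Step 3: $b_L$ is isolated.} The module $U$ is the identity component of a $P$-graded Morita equivalence, so it induces a Morita equivalence between $\cO K_0\tilde b$ and $\cO M_0\tilde c$ \cite[\S3]{Marcus}. The diagonal copy of $Z(\tH)^F$ acts trivially on $\bY$, and so on $U$. Hence $X=\cO\otimes_{\cO Z_0}U$ is a module for $K\rtimes(\bM^F/Z(\tH)^F)$, and it induces a Morita equivalence between our blocks of $\widehat K$ and $\widehat M$. Pull $X$ back to $\Delta_1=\widehat K\rtimes H_1$. It is stable under $\widehat K\rtimes H$.

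By Proposition \ref{BR} and Mackey's formula, $U$ is projective relative to a subgroup $\{(gmg^{-1},m)\mid m\in\bM^F\}$ with $g\in\tH^F$. The corresponding subgroup of $\Delta_1$ meets $\widehat K\times1$ and $1\times\widehat M$ in copies of the $p'$-group $\mu$, and $X$ is projective relative to it. So Proposition \ref{extend}(1) applies, and $B$ is basic Morita equivalent to a block of a central extension of $H$. As $\bM$ is proper, $\nu(H)<\nu(G)$. This contradiction proves (1).

\emph{Step 4: proof of (2).} Let $L$ be generic. If $p$ divided $|Z(\bG)^F|$, then $\bG^F=SL_n^\varepsilon(q)$ with $p\mid\gcd(n,q-\varepsilon)$. The only isolated block would be the principal block, and for $p\geq5$ the Sylow $p$-subgroups of $PSL_n^\varepsilon(q)$ are non-abelian. So $p\nmid|Z(\bG)^F|$. This is also the order of the group of outer diagonal automorphisms, and (2) follows from Step 1.

If $L/Z(L)$ has Lie type in characteristic $p$, then $p\nmid|Z(L)|$ and $D\cap L$ is a Sylow subgroup of $L$. As it is abelian, $L/Z(L)\cong PSL_2(p^n)$, and only inner automorphisms centralise it. For every other quasisimple group, $Z(L)$ and $\Out(L)$ are $\{2,3\}$-groups \cite{ATLAS}.
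\end{proof}

\subsection{Reflections in the Inertial Quotient}

The inertial quotient of a block can be smaller than that of a block it covers; see \cite[Lemma 4.11]{McK}. The loss is measured by a commutator pairing that goes back to Dade \cite{Dade73}. The next two lemmas give a criterion for a reflection to survive.

\begin{lemma}\label{clifford}
Let $C_0\lhd C$ be normalised by an element $x$ with $[x,C]\leq C_0$, and let $\varphi\in\IBr(C_0)$ be fixed by $x$. Suppose that, for every $p'$-element $y\in C$ fixing $\varphi$, the element $x$ fixes each extension of $\varphi$ to $C_0\langle y\rangle$. Then $x$ fixes every block of $C$ that covers the block of $\varphi$.
\end{lemma}
\begin{proof}
Let $\psi$ be an irreducible Brauer character of the stabiliser $C_\varphi$ lying over $\varphi$. For each $p'$-element $y\in C_\varphi$, the restriction of $\psi$ to $C_0\langle y\rangle$ is a sum of extensions of $\varphi$. So ${}^x\psi(y)=\psi(y)$, and $x$ fixes $\psi$. By Clifford's correspondence, $x$ fixes every irreducible Brauer character of $C$ over $\varphi$. Each block in question contains such a character.
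\end{proof}

\begin{lemma}\label{cyclic}
Let $c$ be a block of a finite group $X$ with maximal Brauer pair $(T,f)$, where $T$ is abelian and $T/(T\cap Z(X))$ is cyclic. Let $\varphi$ be the unique irreducible Brauer character of $f$. Let $y$ be an automorphism of $X$ that centralises $T$ and fixes $f$. Suppose that $y$ stabilises a basic set of ordinary characters of $c$ and fixes one of its members. Then $y$ fixes every extension of $\varphi$ to $N_X(T,f)$.
\end{lemma}
\begin{proof}
By Brauer's permutation lemma, $y$ fixes a member of $\IBr(c)$. The block of $X/(T\cap Z(X))$ dominated by $c$ has cyclic defect groups and the same Brauer characters as $c$. For such a block, taking heads of Green correspondents is an equivariant bijection onto the simple modules of the Brauer correspondent \cite[\S4]{KS}. Since $N_X(T,f)/C_X(T)$ is cyclic, these correspond in turn to the extensions of $\varphi$. So $y$ fixes one extension. The others are its products with the linear characters of $N_X(T,f)/C_X(T)$, and $y$ centralises this group because it centralises $T$.
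\end{proof}

We will find the fixed character by its degree polynomial. This polynomial is determined by the multiplicities of the character in the Deligne--Lusztig characters. It is therefore preserved by the operations described in Construction \ref{constr}.

\begin{lemma}\label{degree}
Let $\mathbf{J}$ be a simple algebraic group of type $A$, $B$, $C$, $D$, $E_6$ or $E_7$, with a Frobenius endomorphism. Consider a unipotent $e$-Harish-Chandra series above a maximal proper $e$-split Levi subgroup. Then some member of the series has a degree polynomial that no other member has.
\end{lemma}
\begin{proof}
If the series contains the trivial character, take that. The other series of ${}^3D_4$, $E_6$, ${}^2E_6$ and $E_7$ are listed in \cite[Table 2]{BMM}, where the claim can be read off.

In the classical types, the members of the series are obtained from a fixed $\beta$-set or symbol by adding one hook or cohook of a fixed length $d$ \cite[\S3]{BMM}. This replaces one entry $u$ by $u+d$. Up to a constant, the exponent of $q$ dividing the degree polynomial is the sum of $\min(v,v')$ over all pairs of entries. Raising $u$ increases this sum by
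\[\sum_v\min\bigl(d,\max(v-u,0)\bigr),\]
where $v$ runs over the entries. This is a strictly decreasing function of the entry $u$. So different values of $u$ give different degree polynomials, and it suffices to find a value that gives just one character.

In type $A$, and for a symbol with equal rows, every admissible value does so. Suppose the rows differ, and consider hooks. Each row is a $d$-core, so it has exactly $d$ entries that can be raised, and these determine the row. Hence at least two values can be raised in one row only. At most one of these moves produces a symbol with equal rows, which labels two characters, and we choose another. For cohooks, first interchange the two rows at all positions $v$ with $\lfloor v/d\rfloor$ odd. This turns cohooks into hooks, and preserves both the entries and the equality of rows.
\end{proof}

\begin{lemma}\label{noncyclic}
In Theorem \ref{lie}, suppose that $s$ is isolated and that $T=\widetilde T\cap\bG^F$ is not cyclic. Then $W$ is generated by reflections of $T$, and $W$ is not cyclic.
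\end{lemma}
\begin{proof}
Since $s$ is isolated, $\bC$ is semisimple modulo $Z(\tG^*)$. So $T=\prod T_J$ and $W=\prod W_J$, where $J$ runs over the $F$-orbits of simple factors of $\bC$. By \cite[\S3, Tables 1 and 3]{BMM}, $W_J$ is a reflection group whose rank is the rank of $T_J$, and it is non-cyclic if this rank is at least $2$. We may therefore assume that two of the groups $W_J$ have rank $1$. It suffices to show that their orders have a common factor.

When an isolated centraliser has more than one orbit of simple factors, $F$ acts on its Dynkin diagram with order at most $2$. The one exception is $A_1(q)A_1(q^3)$ in ${}^3D_4(q)$, where both groups $W_J$ have order $2$. In the other cases the same tables show that a group $W_J$ of rank $1$ has order $2$ if $e\leq2$, and order divisible by $e/\gcd(e,2)>1$ if $e\geq3$.
\end{proof}

We can now show that the action of $\EE$ restricts the components.

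\begin{theorem}\label{components}
Let $G$ and $B$ be as in the conclusion of Theorem \ref{isolated}, and suppose that $R(\EE)$ is cyclic. Then for every component $L$ of $G$, either $D\cap L$ is cyclic or $L/Z(L)\cong PSL_2(p^n)$ for some $n$.
\end{theorem}
\begin{proof}
Put $T=D\cap L$ and $S=L/Z(L)$. Suppose that $T$ is not cyclic and that $S$ is not $PSL_2(p^n)$. Then $S$ does not have Lie type in characteristic $p$. We will find a non-cyclic reflection subgroup of $\EE$.

By Lemma \ref{index} we may replace $G$ by $G_0$, so that $L\lhd G$. The group $D$ lies in the normal subgroup $LC_G(L)$, which is a central product over a $p'$-group. Hence $D=T\times C_D(L)$. An element $x\in N_L(T)$ that acts as a reflection on $T$ therefore acts as a reflection on $D$, and it gives an element of $\EE$ if it fixes $e_D$. There are four cases.

\begin{itemize}
\item \emph{$L$ is generic and $F$ is a Frobenius endomorphism.} We showed in the proof of Theorem \ref{isolated} that $p\nmid|Z(\bG)^F|$. Apply Construction \ref{constr}, with $t=1$. By Proposition \ref{local} we may work with $\widehat B$ and a maximal pair $(D,\hat e)$. Here $\tG^F=K_0\times Z(\tG)^F_p$, so Theorem \ref{lie} also describes the blocks of $\widehat K$. The group $C_D(L)$ centralises $\widehat K$.

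Put $C=C_{\widehat G}(D)$ and $C_0=C\cap\widehat K=C_{\widehat K}(T)$. Let $f$ be a block of $C_0$ covered by $\hat e$. Then $(T,f)$ is a maximal pair for a block of $\widehat K$ covered by $\widehat B$, and this block lies in an isolated series. Let $W$ be its inertial quotient, and let $\varphi$ be the irreducible Brauer character of $f$. By Lemma \ref{noncyclic}, it suffices to show that every $x\in N_{\widehat K}(T,f)$ that acts as a reflection fixes $\hat e$. Note that $[x,C]\leq C_0$.

Let $\bL$ be as in Theorem \ref{lie}(2). Let $\bX$ be the centraliser in $\tG$ of the largest $\Phi_e$-subtorus of $Z(\bL)$ centralised by $x$. Then $\bL$ is a maximal proper $e$-split Levi subgroup of $\bX$, and $\bX\neq\tG$ because $T$ is not cyclic. The corresponding subgroup $X$ of $\widehat K$ contains $C_0$ and $x$, and it centralises $C_T(x)$. Let $c$ be the block of $X$ with maximal pair $(T,f)$.

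Exactly one $F$-orbit of simple factors of $C_{\bX^*}(s)$ is not contained in $\bL_s$. As $\bX$ is a proper Levi subgroup, these factors have one of the types in Lemma \ref{degree}. By that lemma and Theorem \ref{lie}(3), one member of the basic set of $c$ is singled out by its degree polynomial.

Let $y\in C$ be a $p'$-element fixing $\varphi$. It normalises $\bL$ and commutes with $x$ modulo $C_0$, so it normalises $\bX$ and fixes $c$. It stabilises the basic set, which consists of the characters of $c$ in series labelled by $p'$-elements, and it fixes the member just found. By Lemma \ref{cyclic}, $y$ fixes an extension of $\varphi$ to $C_0\langle x\rangle$. Thus $\varphi$ extends to $C_0\langle x,y\rangle$. This group is abelian modulo $C_0$, so $x$ fixes every extension of $\varphi$ to $C_0\langle y\rangle$. Lemma \ref{clifford} now shows that $x$ fixes $\hat e$.

\item \emph{$L$ is generic and $F$ is not a Frobenius endomorphism.} As $T$ is not cyclic, $L={}^2F_4(2^{2m+1})$. By \cite{Malle}, $b_L$ is either the principal block or the block of an element of order $3$ with centraliser of type ${}^2A_2$. Its inertial quotient is one of the reflection groups $D_{16}$, $G_8$, $G_{12}$ and $S_3$, each generated by reflections of $2$-power order.

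Let $f$ be a block of $C_0=C_L(T)$ covered by $e_D$, with Brauer character $\varphi$. Let $x\in N_L(T,f)$ be a $2$-element, and let $y\in C_G(D)$ be a $p'$-element fixing $\varphi$. Then $x$ multiplies the extensions of $\varphi$ to $C_0\langle y\rangle$ by a linear character $\kappa$ of $2$-power order. The number $n=|\Out(L)|$ is odd and $y^n\in C_0C_G(L)$, so $\kappa(y^n)=1$. Hence $\kappa=1$, and $x$ fixes $e_D$ by Lemma \ref{clifford}.

\item \emph{$S$ is the Baby Monster and $p=5$, or $S$ is the Monster and $p\in\{5,7\}$.} Here $\Out(S)=1$, so $G=LC_G(L)$ and $\EE$ contains the inertial quotient of $b_L$. By \cite{ATLAS,Sambale}, $T\cong C_p\times C_p$, and in the three cases $C_S(T)$ is $T\times S_5$, $T\times U_3(5)$ and $T\times L_2(7)$. The automiser of $T$ is $4S_4$ for $p=5$ and $3\times2S_4$ for $p=7$.

In the first case $N_S(T)=(5^2{:}4S_4)\times S_5$, so the inertial quotient has index at most $2$ in the automiser. In the other two it is the whole automiser, since the canonical character is the Steinberg character. Thus it contains the reflection group $G(4,2,2)$ if $p=5$, and $G_5$ if $p=7$.

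\item \emph{The remaining groups.} Now $S$ is alternating, sporadic or the Tits group, or $L$ is an exceptional covering group. We find a perfect subgroup $X$ with $T\leq X\leq S$ such that $\Aut_X(T)$ contains a non-cyclic reflection group, and every $p'$-element of $C_{\Aut(S)}(T)$ centralises $X$.

If $S=A_n$, then $T$ is generated by $w\geq2$ disjoint $p$-cycles; for the double cover see \cite{Cabanes}. Let $X$ be the alternating group on the support of $T$. Then $\Aut_X(T)$ contains the reflection group $(C_{(p-1)/2})^w$. Otherwise $T\cong C_p\times C_p$. The possibilities, and a choice of $X$ for each, are obtained from \cite{ATLAS,Sambale} and are as follows. Apart from $Co_1$ with $p=5$, where $C_S(T)=T\times A_5$, the group $T$ is a Sylow subgroup.

\begin{center}\small
\begin{tabular}{l c c c}
\hline\hline
$S$ & $p$ & $X$ & Reflection group\\
\hline
$J_2$, $G_2(4)$, $Suz$, $Co_1$ & $5$ & $J_2$ & $D_{12}$\\
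$He$ & $5$ & $He$ & $G(4,2,2)$\\
${}^2F_4(2)'$, $F_4(2)$ & $5$ & ${}^2F_4(2)'$ & $G(4,2,2)$\\
$O_8^+(2)$, ${}^2E_6(2)$, $Fi_{22}$, $Fi_{23}$, $Fi_{24}'$ & $5$ & $O_8^+(2)$ & $G(4,2,2)$\\
$Co_1$, $Th$ & $7$ & $S$ & $G_5$\\
$F_4(2)$, Baby Monster & $7$ & $F_4(2)$ & $G_5$\\
${}^2E_6(2)$ & $7$ & ${}^3D_4(2)$ & $G_4$\\
Monster & $11$ & $S$ & $G_{16}$\\
\hline
\end{tabular}
\end{center}

Let $\widehat X$ be the derived subgroup of the preimage of $X$ in $L$. Every $p'$-element of $C_G(D)$ centralises $X$, and so centralises the perfect group $\widehat X$ by the three subgroups lemma. The idempotent $e_D$ is a linear combination of $p'$-elements, so $N_{\widehat X}(T)$ fixes it.
\end{itemize}
In every case $R(\EE)$ is non-cyclic, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

It remains to remove the good components, one conjugacy class at a time.

\begin{lemma}\label{remove}
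Let $G$ and $B$ be as in the conclusion of Theorem \ref{isolated}.
\begin{enumerate}
\item If $G$ has no components, then $D\lhd G$.
\item If $b_L$ is good for some component $L$, then $B$ is splendidly Rickard equivalent to a block of a group $G'$ with $\nu(G')<\nu(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $F^*(G)=O_p(G)Z(G)$. The abelian group $D$ contains $O_p(G)$, so $D\leq C_G(F^*(G))\leq F^*(G)$. Hence $D=O_p(G)$.

For (2), let $L_i={}^{g_i}L$, for $1\leq i\leq t$, be the conjugates of $L$. Let $N$ be their product, and put $K=NC_G(N)$. By Theorem \ref{isolated}(2), $K$ contains $DF^*(G)$, so $p\nmid[G:K]$ by Lemma \ref{index}. In particular, the group $\Gamma$ of automorphisms of $L$ induced by $N_G(L)$ satisfies $p\nmid[\Gamma:\Inn(L)]$. It stabilises $b_L$ because $B$ is reduced.

Let $Q$ and $X$ be the subgroup and the complex that goodness provides for $\Gamma$, and let $c_L$ be the Brauer correspondent of $b_L$ in $N_L(Q)$. Write $b_i$, $c_i$, $Q_i$ and $X_i$ for the conjugates of $b_L$, $c_L$, $Q$ and $X$ by $g_i$. Put $H=N_G(Q_1\cdots Q_t)$ and $M=H\cap K$. Since $Q$ is characteristic in a defect group of $b_L$, the group $H$ contains the normaliser of a defect group of the block of $N$ covered by $B$. So $G=KH$ by a Frattini argument.

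Let $b_0$ be the block of $C_G(N)$ covered by $B$. The groups $K$ and $M$ are central products over $p'$-groups. So the block of $K$ covered by $B$ is $b_1\otimes\dots\otimes b_t\otimes b_0$, and $c_1\otimes\dots\otimes c_t\otimes b_0$ is a block of $M$. The complex
\[X_1\otimes\dots\otimes X_t\otimes\cO C_G(N)b_0\]
is a splendid Rickard complex between them. If $h\in H$ conjugates $L_i$ to $L_j$, then $g_j^{-1}hg_i$ induces an element of $N_\Gamma(Q)$, so ${}^hX_i$ is homotopy equivalent to $X_j$. Hence the homotopy class of the tensor product is $H$-stable, and so is the block of $M$.

By Proposition \ref{extend}(2), $B$ is splendidly Rickard equivalent to a block of a central extension $G'$ of $H$. Since $O_p(L)=1$, the subgroup $N_L(Q)$ is proper in $L$, and therefore $\nu(G')=\nu(H)<\nu(G)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{reduction}]
Let $B$ be a block of $G$ with abelian defect group $D$. Assume either that $R(\EE)$ is cyclic, or that the hypothesis of Theorem \ref{reduction} holds. Suppose that $B$ is a counterexample to Brou\'e's conjecture, with $\nu(G)$ minimal subject to this assumption. By Proposition \ref{local}, we may take $G$ and $B$ as in the conclusion of Theorem \ref{isolated}.

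If $G$ had no components, then $B$ would be its own Brauer correspondent by Lemma \ref{remove}(1). So $G$ has a component $L$. We have $p\nmid|Z(L)|$, and $b_L$ is isolated, with non-trivial abelian defect groups. This block is good:
\begin{itemize}
\item in the setting of Theorem \ref{reduction}, by hypothesis;
\item when $R(\EE)$ is cyclic, by Theorem \ref{components} and Proposition \ref{good}.
\end{itemize}
By Lemma \ref{remove}(2), $B$ is splendidly Rickard equivalent to a block $B'$ of a group $G'$ with $\nu(G')<\nu(G)$. By Proposition \ref{local}, $B'$ has the same defect group and inertial action as $B$, and the Brauer correspondents of $B$ and $B'$ are Morita equivalent. So $B'$ is a smaller counterexample, a contradiction.

The four special cases of Theorem \ref{main} follow from Lemma \ref{cases}.
\end{proof}

\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{Alperin} J. L. Alperin, \emph{Local representation theory}, Cambridge University Press, 1986.

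\bibitem{AM} C. G. Ardito and E. McKernon, \emph{$2$-blocks with an abelian defect group and a freely acting cyclic inertial quotient}, preprint, 2020.

\bibitem{BP} R. Boltje and P. Perepelitsky, \emph{$p$-permutation equivalences between blocks of group algebras}, J. Algebra \textbf{664} (2025).

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, \emph{Derived categories and Deligne--Lusztig varieties II}, Ann. of Math. \textbf{185} (2017).

\bibitem{BR} C. Bonnaf\'e and R. Rouquier, \emph{Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig}, Publ. Math. IH\'ES \textbf{97} (2003).

\bibitem{Bouc} S. Bouc, \emph{R\'esolutions de foncteurs de Mackey}, Proc. Sympos. Pure Math. \textbf{63} (1998).

\bibitem{Broue} M. Brou\'e, \emph{Isom\'etries parfaites, types de blocs, cat\'egories d\'eriv\'ees}, Ast\'erisque \textbf{181--182} (1990).

\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, \emph{Generic blocks of finite reductive groups}, Ast\'erisque \textbf{212} (1993).

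\bibitem{Cabanes} M. Cabanes, \emph{Local structure of the $p$-blocks of $\tilde S_n$}, Math. Z. \textbf{198} (1988).

\bibitem{CE} M. Cabanes and M. Enguehard, \emph{On blocks of finite reductive groups and twisted induction}, Adv. Math. \textbf{145} (1999).

\bibitem{CM} M. Cohen and S. Montgomery, \emph{Group-graded rings, smash products, and group actions}, Trans. Amer. Math. Soc. \textbf{282} (1984).

\bibitem{ATLAS} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem{Dade73} E. C. Dade, \emph{Block extensions}, Illinois J. Math. \textbf{17} (1973).

\bibitem{Dade84} E. C. Dade, \emph{Extending group modules in a relatively prime case}, Math. Z. \textbf{186} (1984).

\bibitem{En00} M. Enguehard, \emph{Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais}, J. Algebra \textbf{230} (2000).

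\bibitem{En08} M. Enguehard, \emph{Vers une d\'ecomposition de Jordan des blocs des groupes r\'eductifs finis}, J. Algebra \textbf{319} (2008).

\bibitem{FS} P. Fong and B. Srinivasan, \emph{The blocks of finite general linear and unitary groups}, Invent. Math. \textbf{69} (1982).

\bibitem{GH} M. Geck and G. Hiss, \emph{Basic sets of Brauer characters of finite groups of Lie type}, J. Reine Angew. Math. \textbf{418} (1991).

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

\bibitem{HZZ} X. Hu, K. Zhang and Y. Zhou, \emph{Hyperfocal subalgebras of hyperfocal abelian Frobenius blocks}, arXiv:2602.20613.

\bibitem{HLZ} X. Huang et al., \emph{The strengthened Brou\'e abelian defect group conjecture for $SL(2,p^n)$ and $GL(2,p^n)$}, J. Algebra (2023).

\bibitem{Kantor} W. M. Kantor, \emph{Linear groups containing a Singer cycle}, J. Algebra \textbf{62} (1980).

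\bibitem{KL} R. Kessar and M. Linckelmann, \emph{On blocks with Frobenius inertial quotient}, J. Algebra \textbf{249} (2002).

\bibitem{KM13} R. Kessar and G. Malle, \emph{Quasi-isolated blocks and Brauer's height zero conjecture}, Ann. of Math. \textbf{178} (2013).

\bibitem{KM25} R. Kessar and G. Malle, \emph{Characters and blocks of finite reductive groups}, preprint, 2023.

\bibitem{KS} S. Koshitani and B. Sp\"ath, \emph{The inductive Alperin--McKay and blockwise Alperin weight conditions for blocks with cyclic defect groups}, arXiv:1310.5512.

\bibitem{KP} B. K\"ulshammer and L. Puig, \emph{Extensions of nilpotent blocks}, Invent. Math. \textbf{102} (1990).

\bibitem{Linckelmann} M. Linckelmann, \emph{The block theory of finite group algebras}, Vols. I and II, Cambridge University Press, 2018.

\bibitem{Malle} G. Malle, \emph{Die unipotenten Charaktere von ${}^2F_4(q^2)$}, Comm. Algebra \textbf{18} (1990).

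\bibitem{Marcus} A. Marcus, \emph{On equivalences between blocks of group algebras: reduction to the simple components}, J. Algebra \textbf{184} (1996).

\bibitem{McK} E. McKernon, \emph{$2$-Blocks whose defect group is homocyclic and whose inertial quotient contains a Singer cycle}, J. Algebra \textbf{563} (2020).

\bibitem{Miller} S. K. Miller, \emph{On endosplit $p$-permutation resolutions and Brou\'e's conjecture for $p$-solvable groups}, preprint, 2024.

\bibitem{Okuyama} T. Okuyama, \emph{Derived equivalences in $SL(2,q)$}, preprint, 2000.

\bibitem{Puig88} L. Puig, \emph{Nilpotent blocks and their source algebras}, Invent. Math. \textbf{93} (1988).

\bibitem{Puig91} L. Puig, \emph{Une correspondance de modules entre les blocs \`a groupes de d\'efaut ab\'eliens}, Geom. Dedicata \textbf{37} (1991).

\bibitem{Puig99} L. Puig, \emph{On the local structure of Morita and Rickard equivalences between Brauer blocks}, Progr. Math. \textbf{178}, Birkh\"auser, 1999.

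\bibitem{PU} L. Puig and Y. Usami, \emph{Perfect isometries for blocks with abelian defect groups and Klein four inertial quotients}, J. Algebra \textbf{160} (1993); and the sequel for cyclic inertial quotients of order $4$, J. Algebra \textbf{172} (1995).

\bibitem{PZ} L. Puig and Y. Zhou, \emph{A local property of basic Morita equivalences}, Math. Z. \textbf{256} (2007).

\bibitem{Rickard89} J. Rickard, \emph{Derived categories and stable equivalence}, J. Pure Appl. Algebra \textbf{61} (1989).

\bibitem{Rickard96} J. Rickard, \emph{Splendid equivalences: derived categories and permutation modules}, Proc. London Math. Soc. \textbf{72} (1996).

\bibitem{Rouquier} R. Rouquier, \emph{The derived category of blocks with cyclic defect groups}, in Lecture Notes in Math. \textbf{1685}, Springer, 1998.

\bibitem{Ruhstorfer} L. Ruhstorfer, \emph{Derived equivalences and equivariant Jordan decomposition}, arXiv:2010.04468.

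\bibitem{Sambale} B. Sambale, \emph{Brou\'e's isotypy conjecture for the sporadic groups and their covers and automorphism groups}, arXiv:1504.01856.

\bibitem{Usami} Y. Usami, \emph{On $p$-blocks with abelian defect groups and inertial index $2$ or $3$, I}, J. Algebra \textbf{119} (1988).

\bibitem{Yoshii} Y. Yoshii, \emph{Brou\'e's conjecture for the nonprincipal block of $SL(2,q)$ with full defect}, J. Algebra \textbf{321} (2009).

\bibitem{ZZ} Q. Zhou and K. Zhang, \emph{$2$-blocks with abelian defect groups and inertial quotient of prime order}, arXiv:2604.09974.

\end{thebibliography}
\end{document}
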